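\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\CP}{\mathbb{CP}^{n-1}}
\newcommand{\h}{\mathfrak h}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\Trees}{\mathit{Trees}}

\title[Anti-classification for convex domains]{Anti-classification results\\ for convex symplectic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Gromov's non-squeezing theorem of 1985 \cite{Gr} showed that an open subset of $\R^{2n}=\C^n$ has symplectic invariants besides its volume and its topology. It launched a program of finding enough invariants to tell such sets apart, and the invariants sought were numbers. Following Ekeland and Hofer \cite{EkH}, but without any normalization, call a function $c$ from domains to $[0,\infty]$ a \emph{capacity} if it is monotone under inclusion, is invariant under symplectomorphisms of $\C^n$, and satisfies $c(\lambda X)=\lambda^2c(X)$. In their survey \cite{CHLS}, Cieliebak, Hofer, Latschev and Schlenk raise the \emph{recognition problem}: within a given class, must two objects on which all capacities agree be symplectomorphic?

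For some classes the answer is negative because of topology or of the boundary. Capacities do not notice a puncture in a ball. Among closed convex bodies, Eliashberg and Hofer \cite{EH} found pairs that are not symplectomorphic although their interiors are. The natural test class, in which neither phenomenon can occur, consists of the open convex domains.

To make the problem precise, let $\mathcal C_n$ be the set of bounded open convex sets $X\subset\C^n$ that contain the origin and have smooth boundary of positive curvature. The $C^\infty$-topology on radial functions makes $\mathcal C_n$ a Polish space. Write $X\cong Y$ if there is a symplectomorphism from $X$ onto $Y$. Nothing is assumed about its behavior near the boundary. Put
\[
d(X,Y)=\inf\{\log\lambda:\ \lambda^{-1}Y\subset\Psi(X)\subset\lambda Y\text{ for a symplectomorphism }\Psi\text{ of }\C^n\}.
\]
This is a version of the \emph{symplectic Banach--Mazur distance} of Ostrover and Polterovich (see \cite{PRSZ,SZ,U}). If $d(X,Y)=0$, then all capacities agree on $X$ and $Y$. The recognition problem thus leads to the question whether $d(X,Y)=0$ implies $X\cong Y$. We know of no earlier answer to either question for open convex domains, or for star-shaped domains with smooth boundary.

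\subsection{Anti-classification: the main results}
We answer both questions negatively in every dimension $2n\ge6$. The failure cannot be repaired by adding further invariants.

\begin{theorem}\label{t.nonborel}
Let $n\ge3$. The relation $\cong$ is a complete analytic subset of $\mathcal C_n\times\mathcal C_n$, and so is not Borel. Moreover, no Borel set agrees with $\cong$ on the pairs $(X,Y)$ with $d(X,Y)=0$.
\end{theorem}

\begin{theorem}\label{t.num}
Let $n\ge3$. There is a compact family $\mathcal F\subset\mathcal C_n$ such that:
\begin{enumerate}
\item any two members of $\mathcal F$ are at distance zero, so every capacity is constant on $\mathcal F$;
\item $\mathcal F$ contains continuum many pairwise non-symplectomorphic domains;
\item no Borel function $f$ from $\mathcal F$ to a Polish space satisfies $f(X)=f(Y)\Leftrightarrow X\cong Y$.
\end{enumerate}
\end{theorem}

The domains in both theorems are invariant under $z\mapsto e^{i\theta}z$ and can be taken arbitrarily $C^\infty$-close to the round ball. Our method does not reach $\R^4$.

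Section \ref{s.inv} constructs the invariant that distinguishes our domains. Section \ref{s.red} constructs the domains. Section \ref{s.q} lists some questions.

\subsection{Examples and earlier work}\mbox{}

\smallskip
\noindent{\bf What can be classified.}

$\bullet$ Convex domains in the plane are classified by their area.

$\bullet$ Open ellipsoids and polydisks are classified by their radii \cite{FHW}.

$\bullet$ Under a nondegeneracy assumption, the interior of a domain determines the actions of the closed characteristics on its boundary \cite{CFHW}. For convex domains, filtered symplectic homology is computed by Clarke's dual action functional \cite{AK}. This ties the topology of the set of shortest closed characteristics to symplectic invariants \cite{AEK,Ma}. Theorem \ref{t.inv} below is a relative of these results. We prove it directly, because we need integer coefficients and highly degenerate boundaries.

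\smallskip
\noindent{\bf What cannot be classified.}

$\bullet$ Foreman and Gorodetski \cite{FG} showed that topological conjugacy of diffeomorphisms has no complete numerical invariants in dimension at least two and is not Borel in dimension at least five. See \cite{P,Ku} for related results.

$\bullet$ Anti-classification theorems are known for complex manifolds \cite{HK} and for open surfaces and $3$-manifolds \cite{BS,IW}. In contrast to the latter examples, our domains are all diffeomorphic to a ball.

\smallskip
\noindent{\bf The source of the method.}
The plan of the proof comes from \cite{FG}. There, data are written on an infinite sequence of shrinking pieces, with amplitudes that decay fast enough for the result to be $C^\infty$. Equivalences are infinite compositions that move each point only finitely often, and spare dimensions keep the pieces from colliding. We use all three devices.

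In \cite{FG} the pieces are permuted. Symplectic pieces of different sizes cannot be exchanged, so we nest them and twist them. The obstruction to untwisting is of $\varprojlim^1$ type. That such obstructions can be non-Borel goes back to Solecki's work on actions of $\Z^{\N}$ \cite{So} (see also \cite{BLP}), and the use of two primes in Lemma \ref{l.arith} is in the spirit of that work. The passage from an infinite composition to a symplectomorphism of interiors is in the spirit of \cite{EH}.

\subsection{Borel sets, analytic sets and reductions}
A subset of a Polish space is \emph{analytic} if it is a continuous image of a Borel set. An analytic set is \emph{complete} if every analytic set is its preimage under some Borel map. Complete analytic sets are not Borel, so membership in them cannot be decided by evaluating and comparing countably many Borel invariants. The relation $\cong$ is analytic, since a symplectomorphism is coded by its values at rational points, and being such a code is a Borel condition.

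Let $\Trees$ be the compact space of nonempty subsets of $\N^{<\N}$ that are closed under initial segments. A tree is \emph{ill-founded} if it has an infinite branch, and \emph{well-founded} otherwise. The ill-founded trees form a complete analytic set \cite[27.1]{Ke}.

\subsection{Trees, $2$-adic integers and Theorems \ref{t.nonborel} and \ref{t.num}}
Write $s(z)=\pi|z|^2$, and let $[z]\in\CP$ be the complex line through $z\ne0$. For a smooth function $F\ge0$ on $\CP$, put
\[
X_F=\{0\}\cup\{z\ne0:\ s(z)<1+F([z])\}.
\]
If $F$ is $C^2$-small, then $X_F\in\mathcal C_n$. Let $\Z_p$ denote the $p$-adic integers. What we actually prove is the following.

\begin{theorem}\label{t.main}
Let $n\ge3$. There is a continuous map
\[
\mathbf R:\Trees\times\Z_2\to C^\infty(\CP),
\]
with nonnegative values in any prescribed neighborhood of $0$, such that the domains $X_{T,\alpha}=X_{\mathbf R(T,\alpha)}$ have these properties.
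\begin{enumerate}
\item $d(X_{T,\alpha},X_{T,\beta})=0$ for all $T,\alpha,\beta$.
\item If $T$ is ill-founded, or if $\alpha-\beta\in\Z$, then $X_{T,\alpha}\cong X_{T,\beta}$.
\item If $T$ is well-founded and $\alpha\notin\Q$, then $X_{T,\alpha}\not\cong X_{T,0}$.
\item If $T=\{\emptyset\}$, then for each $\alpha$ there are only countably many $\beta$ with $X_{T,\alpha}\cong X_{T,\beta}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{t.nonborel} and \ref{t.num} from Theorem \ref{t.main}]
Fix $\alpha\in\Z_2\setminus\Q$. The continuous map $T\mapsto(X_{T,\alpha},X_{T,0})$ takes values in the pairs at distance zero, and the preimage of $\cong$ is the set of ill-founded trees. This gives Theorem \ref{t.nonborel}.

For Theorem \ref{t.num}, take $T=\{\emptyset\}$ and $\mathcal F=\{X_{T,\alpha}:\alpha\in\Z_2\}$. Its first two items follow from (1) and (4). Suppose that $f$ is as in its third item. By (2), the Borel function $\alpha\mapsto f(X_{T,\alpha})$ is invariant under $\alpha\mapsto\alpha+1$. This translation is ergodic for Haar measure, so the function is constant almost everywhere. That contradicts (4).
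\end{proof}

\section{What the interior remembers}\label{s.inv}

\subsection{Statement of the result}
All homology has integer coefficients. A \emph{tower} is an inverse sequence $A_1\leftarrow A_2\leftarrow\cdots$ of abelian groups. Two towers are \emph{pro-isomorphic} if, after passing to subsequences, they can be interleaved in a single tower. In that case they have isomorphic groups $\varprojlim A_j$ and isomorphic groups $\varinjlim\operatorname{Hom}(A_j,\Z)$. Put
\[
Y_F(\delta)=\{z\in S^{2n-1}:F([z])<\delta\}.
\]

\begin{theorem}\label{t.inv}
There is a $C^2$-neighborhood $\mathcal U$ of $0$ in $C^\infty(\CP)$ with the following property. Suppose that $F,F'\in\mathcal U$ have minimum $0$ and that $X_F\cong X_{F'}$. Then for every $m$ the towers $\widetilde H_m(Y_F(\delta))$ and $\widetilde H_m(Y_{F'}(\delta))$, $\delta\downarrow0$, are pro-isomorphic.
\end{theorem}

Here is the idea. We attach a graded group to every Hamiltonian in a suitable class, in the manner of \cite{FH,V,Tr}. \emph{Steep} Hamiltonians, which are constant near $\partial X_F$, can be transported by any symplectomorphism of the interior. For \emph{gentle} Hamiltonians the group can be read off directly. We deform the steep ones into the gentle ones.

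\subsection{A homology group for Hamiltonians}
Let $K:\C^n\to\R$ be a $C^1$ function with Lipschitz gradient. For a loop $\gamma=\sum_k\gamma_ke^{2\pi ikt}$ in $H^{1/2}(\R/\Z,\C^n)$, put
\[
\mathcal A_K(\gamma)=\pi\sum_kk|\gamma_k|^2-\int_0^1K(\gamma(t))\,dt .
\]
The first term is the symplectic area enclosed by $\gamma$. The critical points of $\mathcal A_K$ are the $1$-periodic orbits of $\dot\gamma=i\nabla K(\gamma)$, and the critical values are their \emph{actions}.

Let $p\le1\le q$ be integers, and let $E_{p,q}$ be the finite-dimensional space of loops with modes $p\le k\le q$. Say that $K$ has \emph{type} $(p,q)$ if, for some $\varepsilon>0$, both $K-(p-1+\varepsilon)s$ and $(q+1-\varepsilon)s-K$ are convex. Every $K$ has type $(p,q)$ once $-p$ and $q$ are large.

If $K$ has type $(p,q)$, then $\mathcal A_K$ is strongly convex along the loops $u$ with modes $k>q$, and strongly concave along the loops $v$ with modes $k<p$. We use the saddle point reduction of Amann and Zehnder \cite{Am,AZ} in the following form. For $\gamma\in E_{p,q}$, the value
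\[
f_K(\gamma)=\min_u\max_v\mathcal A_K(\gamma+u+v)=\max_v\min_u\mathcal A_K(\gamma+u+v)
\]
is attained at a unique saddle point, which is a Lipschitz function of $\gamma$. The gradient of $f_K$ is the $E_{p,q}$-component of $\nabla\mathcal A_K$ at that point, and it is Lipschitz. The critical points of $f_K$ correspond to those of $\mathcal A_K$, with the same values. Clearly $f_{K+c}=f_K-c$, and $K\le L$ implies $f_K\ge f_L$.

\begin{lemma}\label{l.circ}
Suppose that $K$ has type $(1,1)$ and is invariant under $z\mapsto e^{i\theta}z$. Then $f_K=s-K$ on $E_{1,1}=\C^n$. The $1$-periodic orbits of $K$ are the loops $e^{2\pi it}z$ with $z$ a critical point of $s-K$.
\end{lemma}

\begin{proof}
We have $\nabla K(e^{2\pi it}z)=e^{2\pi it}\nabla K(z)$. Hence $\nabla\mathcal A_K(e^{2\pi it}z)\in E_{1,1}$, and the saddle point is $u=v=0$.
\end{proof}

Fix $\kappa=0.95$. Call $K$ \emph{admissible} if $K-\kappa s$ is constant outside a compact set. For such $K$ put $Z_K=\{f_K\ge0\}\subset E_{p,q}$ and
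\[
\h_m(K)=H_{m+2n(1-p)}(E_{p,q},\,E_{p,q}\setminus Z_K).
\]
Here $(p,q)$ is any sufficiently late term of the sequence
\[
(1,1),\ (0,1),\ (0,2),\ (-1,2),\ (-1,3),\ \dots
\]
If $K\le L$, inclusion induces a \emph{monotone map} $\h(K)\to\h(L)$.

The groups obtained from consecutive terms are identified as follows. Let $E'\to E$ be the projection that forgets the new mode, and let $f',f$ be the two reduced functions.

If the new mode is $q+1$, then $f'$ is strongly convex on each fiber, with minimum $f$. So the projection is a homotopy equivalence $(E',\{f'<0\})\to(E,\{f<0\})$.

If the new mode is $p-1$, then $f'$ is strongly concave on each fiber, with maximum $f$. So $\{f'\ge0\}\to\{f\ge0\}$ is a proper surjection with compact convex fibers. By the Vietoris--Begle theorem it induces an isomorphism of \v Cech cohomology with compact supports. Now apply the duality $H_j(E,E\setminus Z)\cong\check H_c^{\dim E-j}(Z)$, valid for closed $Z\subset E$. See \cite[Ch.~6, \S9]{Sp} for both facts.

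These identifications commute with monotone maps. Thus $\h$ is a functor on the ordered set of admissible Hamiltonians.

Call $K$ \emph{regular} if it has no $1$-periodic orbit of action $0$. A \emph{regular path} is a family $(K^\tau)_{\tau\in[0,1]}$ of regular admissible Hamiltonians such that $K^\tau-\kappa s$ is constant outside a fixed ball and is continuous in $\tau$ for the $C^1$-norm.

\begin{lemma}\label{l.cont}
A regular path determines an isomorphism $\h(K^0)\to\h(K^1)$. If two regular paths satisfy $K^\tau\le L^\tau$ for all $\tau$, their isomorphisms commute with the monotone maps.
\end{lemma}

\begin{proof}
All $1$-periodic orbits lie in the fixed ball, since $\kappa\notin\Z$. By the Arzel\`a--Ascoli theorem, there is $\varepsilon>0$ such that no $K^\tau$ has an orbit with action in $[-\varepsilon,\varepsilon]$. The gradient of $f_{K^\tau}$ differs by a bounded amount from that of the nondegenerate form $\pi\sum(k-\kappa)|\gamma_k|^2$, so $f_{K^\tau}$ satisfies the Palais--Smale condition. By the deformation lemma, $\h(K^\tau)\to\h(K^\tau+\eta)$ is an isomorphism for $0\le\eta\le\varepsilon$.

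If $\sup|K^\tau-K^{\tau'}|\le\eta\le\varepsilon$, define $\theta_{\tau,\tau'}$ by
\[
\h(K^\tau)\longrightarrow\h(K^{\tau'}+\eta)\xleftarrow{\ \cong\ }\h(K^{\tau'}).
\]
By functoriality this map is independent of $\eta$. For the same reason, $\theta_{\tau',\tau''}\theta_{\tau,\tau'}=\theta_{\tau,\tau''}$ when the three parameters are close. Since $\theta_{\tau,\tau}$ is the identity, these maps are isomorphisms, and their composition along a fine subdivision of $[0,1]$ does not depend on the subdivision. For two paths, use the same subdivision and the same $\eta$.
\end{proof}

\subsection{Gentle and steep Hamiltonians}
Fix $F$ with minimum $0$. Put $\rho(z)=s(z)/(1+F([z]))$ and $\rho(0)=0$, so that $X_F=\{\rho<1\}$. Fix a cutoff function $\chi$ equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$, and put
\[
\sigma=s+\chi(s)(\rho-s).
\]
Then $\sigma\le s$. The second derivatives of $\rho-s$ and $\sigma-s$ are $O(\|F\|_{C^2})$ on $\C^n\setminus\{0\}$. So we can choose $\mathcal U$ such that, for $F\in\mathcal U$:
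\begin{itemize}
\item[(U1)] $\{\sigma\le3\}\subset\{s<4\}$, and the Lipschitz constant of $\nabla\sigma$ is less than $2\pi/\kappa$;
\item[(U2)] $t\rho$ has type $(1,1)$ for $1\le t\le1.1$;
\item[(U3)] $k(\sigma)$ has type $(1,1)$ whenever $\kappa\le k'\le1.1$, $|k''|\le0.07$, and $k''=0$ on $[3,\infty)$.
\end{itemize}
For (U3), note that when $F=0$ the Hessian of $k(\sigma)$ has eigenvalues $2\pi k'$ and $2\pi(k'+2sk'')$. These lie between $2\pi\cdot0.53$ and $2\pi\cdot1.52$.

For a smooth function $k$ on $[0,\infty)$, put $\Delta_k(c)=ck'(c)-k(c)$.

\begin{lemma}\label{l.orbits}
Suppose that $k>0$ and $0\le k'\le\kappa$ on $[3,\infty)$. An orbit of $k(\sigma)$ with period $1$ and action $0$ lies on a level $\sigma=c\le3$ with $\Delta_k(c)=0$. If moreover $c>0$ and $1\le k'(c)\le1.1$, then $k'(c)-1$ is a critical value of $F$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a $1$-periodic orbit on the level $c$. If $c>3$, then $\|\ddot\gamma\|_2\le\kappa\operatorname{Lip}(\nabla\sigma)\|\dot\gamma\|_2$. By (U1) and Wirtinger's inequality, $\gamma$ is constant, and its action is $-k(c)<0$.

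If $c\le3$, then $\sigma=\rho$ near $\gamma$. Since $\rho$ is homogeneous of degree two, the action is $\Delta_k(c)$. Also, $\gamma$ is an orbit of $t\rho$ with $t=k'(c)$. Under the last hypothesis, Lemma \ref{l.circ} and (U2) show that $s-t\rho=s\,(1-t/(1+F))$ has a critical point other than $0$. At that point $1+F=t$ and $dF=0$.
\end{proof}

By Sard's theorem, choose regular values $\delta_j\downarrow0$ of $F$ with $\delta_1\le0.01$. Put $t_j=1+\delta_j$. Choose an open interval $J_j\subset(1,1.1)$ around $t_j$ such that $J_j-1$ contains no critical value of $F$.

\smallskip
\noindent{\bf The gentle Hamiltonians.}
Fix a smooth function $g$ with
\[
g(1)=g'(1)=1,\qquad -0.06\le g''\le0,\qquad g''(1)<0,\qquad g'=\kappa\ \text{ on }[2,\infty).
\]
Fix also a smooth function $\vartheta$ with $-1\le\vartheta''\le0$, such that $\vartheta(c)=c$ on $[0,3/2]$ and $\vartheta$ is constant on $[3,\infty)$. Put
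\[
g_j=g+\delta_j\vartheta,\qquad G_j=g_j(\sigma).
\]
Since $\Delta_k'(c)=ck''(c)$, we have $\Delta_{g_j}>0$ on $[0,1)$ and $\Delta_{g_j}<0$ on $(1,\infty)$. Thus $g_j(c)/c$ increases to its maximum $t_j$ at $c=1$, and then decreases. The $G_j$ are admissible and decrease with $j$.

\begin{lemma}\label{l.gentle}
The tower $\h_{m+1}(G_j)$ is isomorphic to the tower $\widetilde H_m(Y_F(\delta_j))$.
\end{lemma}

\begin{proof}
By (U3) and Lemma \ref{l.circ}, $\h_{m+1}(G_j)=H_{m+1}(\C^n,\{s<G_j\})=\widetilde H_m(\{s<G_j\})$.

We have $g_j(0)<0$, $g_j(3)\le2.98$ and $\sigma\le s$. So $\{s<G_j\}$ lies in $\{0<\sigma<3\}$, where it is given by $g_j(\rho)/\rho>1+F$. It meets the ray through $z\in S^{2n-1}$ in an interval containing the point $\rho=1$ if $F([z])<\delta_j$, and it misses that ray otherwise. Hence radial projection is a homotopy equivalence onto $Y_F(\delta_j)$. These projections commute with the inclusions.
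\end{proof}

\noindent{\bf The steep Hamiltonians.}
Let $R\ge5$. Let $b$ be smooth, with $b=0$ on $[0,R]$, $0\le b'\le\kappa$, and $b'=\kappa$ near infinity. Inductively choose $\eta_j\downarrow0$ in $(0,1/2)$ and smooth nondecreasing functions $h_j\le0$ on $[0,\infty)$ such that:
\begin{itemize}
\item $h_j$ is constant near $0$ and vanishes on a neighborhood of $[1,\infty)$;
\item $h_j\le-j-2$ on $[0,1-\eta_j]$, and $h_{j+1}\le h_j$;
\item $h_j'\ge4$ wherever $-2\le h_j\le-\eta_j$;
\item $(t_j+h_j(c))/c$ and $g_j(c)/c$ lie in $J_j$ whenever $c\le1$ and $h_j(c)\ge-\eta_j$.
\end{itemize}
The last condition holds once $\eta_j$ is small, since it concerns only $c\in[1-\eta_j,1]$. Put $k_j=t_j+h_j+b$ and
\[
K_j=k_j(\sigma)=t_j+h_j(\rho)+b(s).
\]

\begin{lemma}\label{l.steep}
The paths $(1-\tau)K_j+\tau G_j$ are regular. Hence the towers $\h(K_j)$ and $\h(G_j)$ are isomorphic.
\end{lemma}

\begin{proof}
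Apply Lemma \ref{l.orbits} to $k=(1-\tau)k_j+\tau g_j$. On $(1,3]$, both $\Delta_{k_j}$ and $\Delta_{g_j}$ are negative.

Suppose that $c\le1$ and $h_j(c)<-\eta_j$. Then $c<1$, so $\Delta_{g_j}(c)>0$. Also $\Delta_{k_j}(c)>0$, because either $k_j(c)<0$, or else $c\ge1/2$ and $k_j'(c)\ge4$.

So a zero $c\le3$ of $\Delta_k$ has $c\le1$ and $h_j(c)\ge-\eta_j$. Then $c>0$ and $k'(c)=k(c)/c\in J_j$. By Lemma \ref{l.orbits} and the choice of $J_j$, there is no orbit of action $0$. The paths decrease with $j$, so Lemma \ref{l.cont} gives the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{t.inv}}
Let $\Phi:X_F\to X_{F'}$ be a symplectomorphism. The symplectic embeddings
\[
z\mapsto\tau^{-1}(\Phi(\tau z)-\Phi(0))+\tau\Phi(0),\qquad 0<\tau\le1,
\]
of $X_F$ extend smoothly to $D\Phi(0)$ at $\tau=0$. Since the linear symplectic group is connected, we obtain a path $\Phi_\tau$ of symplectic embeddings $X_F\to\C^n$ from the inclusion to $\Phi$. Their images are uniformly bounded, because $\Phi$ is bounded on $X_F$ and Lipschitz on $\frac12X_F$.

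Take $R\ge5$ so large that all these images lie in $\{s<R\}$. Using the same function $b$, construct steep Hamiltonians $K_j$ for $F$ and $K'_j$ for $F'$.

The function $H_j=h_j(\rho)$ has compact support in $X_F$. Extend $H_j\circ\Phi_\tau^{-1}$ by zero, and put
\[
K_j^\tau=t_j+H_j\circ\Phi_\tau^{-1}+b(s).
\]
The map $\Phi_\tau$ preserves the areas enclosed by loops in the contractible set $X_F$. So it carries the $1$-periodic orbits of $K_j$ in $X_F$ to those of $K_j^\tau$ in $\Phi_\tau(X_F)$, and it preserves their actions. All other $1$-periodic orbits are constant and have negative action. Thus $(K_j^\tau)$ is a regular path. These paths decrease with $j$, so the towers $\h(K_j)$ and $\h(K_j^1)$ are isomorphic.

Both $K_j^1$ and $K_j'$ have the form $t+H+b(s)$, with $t>1$ and with $H\le0$ compactly supported in $X_{F'}$. Along either sequence, $t\to1$ and $H\to-\infty$ uniformly on compact subsets of $X_{F'}$. So each term of one sequence majorizes all late terms of the other. The monotone maps therefore interleave the towers $\h(K_j^1)$ and $\h(K'_j)$. Lemmas \ref{l.gentle} and \ref{l.steep} finish the proof.\qed

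\section{Twisted necklaces}\label{s.red}

In this section we prove Theorem \ref{t.main}. We begin with an informal picture.

The zero set of $\mathbf R(T,\alpha)$ is an intersection of nested \emph{necklaces}. A necklace is a thickened surface, made of a closed string with finitely many annular beads. Each bead contains at most two beads of the next necklace, which wind around it one, two or three times. The tree $T$ prescribes this pattern.

A Dehn twist of a bead preserves the necklace but drags its string around the bead. The digits of $\alpha$ prescribe certain twists. If a bead winds $m$ times around its parent, then one twist of the bead can be traded for $m$ twists of the parent. Undoing all the twists therefore amounts to solving an infinite system of linear equations over $\Z$. Every finite part of the system is solvable. For irrational $\alpha$, the whole system is solvable exactly when $T$ has a branch.

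\subsection{The linear system}
Fix $\nu:\N\to\N$ taking every value infinitely often, and put
\[
T^*=\{a\in\N^{<\N}:\nu\circ a\in T\}.
\]
Then $T^*$ is ill-founded if and only if $T$ is. Call $a\in T^*$ \emph{live} if it lies on an infinite branch. Every live node has infinitely many live immediate successors $a^\frown j$. Put $p_a=2$ if $a$ has even length, and $p_a=3$ otherwise.

We define a rooted tree of \emph{beads}. Its vertices are a root $o$, vertices $y_1,y_2,\dots$, and the pairs $(a,j)$ with $a\in T^*$ and $j\ge0$. Every bead $c\ne o$ has a \emph{multiplier} $m_c$.
\begin{itemize}
\item The children of $o$ are $y_1$ and $(\emptyset,0)$. The only child of $y_k$ is $y_{k+1}$. All of these have multiplier $1$.
\item The bead $(a,j)$ has the child $(a,j+1)$, with multiplier $p_a$. If $a^\frown j\in T^*$, it also has the child $(a^\frown j,0)$, with multiplier $1$.
\end{itemize}
The set $V_k$ of beads at distance $k$ from $o$ is finite, and it depends on only finitely many nodes of $T$.

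Let $\Lambda_k$ be the free abelian group with basis $\{v_u:u\in V_k\}$. Define $\mu_k:\Lambda_{k+1}\to\Lambda_k$ by $\mu_kv_c=m_cv_u$, where $u$ is the parent of $c$. For $\alpha=\sum_j\alpha_j2^j\in\Z_2$, with $\alpha_j\in\{0,1\}$, put
\[
b_0^\alpha=0,\qquad b^\alpha_{j+1}=\alpha_j\,v_{(\emptyset,j)}\in\Lambda_{j+1}.
\]
We consider the following system in unknowns $\lambda_k\in\Lambda_k$:
\begin{equation}\label{e.sys}
\lambda_0=0,\qquad \lambda_k+b_k^\alpha=\mu_k\lambda_{k+1}+b_k^\beta\quad(k\ge0).
\end{equation}

\begin{lemma}\label{l.arith}
\begin{enumerate}
\item Every finite part of \eqref{e.sys} is solvable.
\item If $T$ is ill-founded, or if $\alpha-\beta\in\Z$, then \eqref{e.sys} is solvable.
\item Let $T$ be well-founded. The group of pairs $(\ell,(\lambda_k))$ with $\ell\in\Z$ and $\lambda_k=\mu_k\lambda_{k+1}+\ell b_k^\alpha$ for all $k$ is isomorphic to $\Z^2$ if $\alpha=0$, and to $\Z$ if $\alpha\notin\Q$.
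\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda(u)$ for the coordinate at the bead $u$. Put $x_a=\lambda(a,0)$ for $a\in T^*$, and $x_a=0$ otherwise.

The equations at $o$ and at the $y_k$ say that $\lambda(y_k)$ is independent of $k$ and that $\lambda(o)=\lambda(y_1)+x_\emptyset$. So the condition $\lambda_0=0$ can always be met by the choice of $\lambda(y_1)$. For (1), choose the last unknown arbitrarily, solve downwards, and then make this adjustment.

The equation at $(a,j)$ reads
\[
\lambda(a,j)=p_a\lambda(a,j+1)+x_{a^\frown j}+d_{a,j}.
\]
Here $d_{a,j}=0$ for $a\neq\emptyset$, while $d_{\emptyset,j}$ is $\beta_j-\alpha_j$ in (2) and $\ell\alpha_j$ in (3). Equivalently, for all $N$,
\[
p_a^N\lambda(a,N)=x_a-\sum_{j<N}p_a^j(x_{a^\frown j}+d_{a,j}).
\]
So integer solutions at the beads $(a,j)$ correspond bijectively to integer families $(x_a)$ such that
\begin{equation}\label{e.padic}
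x_a=\sum_{j\ge0}p_a^j(x_{a^\frown j}+d_{a,j})\quad\text{in }\Z_{p_a},\qquad a\in T^*.
\end{equation}

For (3), well-founded induction gives $x_a=0$ for $a\ne\emptyset$. Then $x_\emptyset=\ell\alpha$. If $\alpha=0$, the free parameters are $\ell$ and $\lambda(y_1)$. If $\alpha\notin\Q$, then $\ell=0$ and only $\lambda(y_1)$ is free.

For (2), if $\beta-\alpha\in\Z$, take $x_\emptyset=\beta-\alpha$ and all other $x_a=0$. Now suppose that $T$ is ill-founded. Put $x_a=0$ for the nodes that are not live. For live $a$, let $j(a)$ be the least $j$ such that $a^\frown j$ is live, and put $n_a=p_a^{j(a)}$.

We claim that every $\xi\in n_a\Z_{p_a}$ can be written as $\sum_jp_a^jx_{a^\frown j}$, summed over the live successors, with $x_{a^\frown j}\in n_{a^\frown j}\Z$. Let $j<j'$ be consecutive indices of live successors, and suppose that the current remainder lies in $p_a^j\Z_{p_a}$. The number $n_{a^\frown j}$ is a power of the other prime, so it is a unit modulo $p_a^{j'}$. Hence we can choose $x_{a^\frown j}\in n_{a^\frown j}\Z$ so that the new remainder lies in $p_a^{j'}\Z_{p_a}$. There are infinitely many live successors, so the remainders tend to $0$. This proves the claim.

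Choose an integer $x_\emptyset$ with $x_\emptyset-(\beta-\alpha)\in n_\emptyset\Z_2$, and apply the claim to this difference. Then apply it recursively to $\xi=x_a$ at each live $a\ne\emptyset$. The result satisfies \eqref{e.padic}.
\end{proof}

\subsection{Construction of the map $\mathbf R$}\mbox{}

\smallskip
\noindent{\bf The surfaces.}
Let $M_u$ be the product of the multipliers along the path from $o$ to $u$, so $M_o=1$. For an interval $I$, write $iI$ for the concentric interval that is $i$ times as long. Choose closed intervals $I_u$ as follows. We require $3I_o\subset(0,1)$. For the children $c$ of a bead $u$, the intervals $3I_c$ are disjoint and lie in the interior of $I_u$. Let $\eta_k=4^{-k}\eta_0$, where $\eta_0\in(0,1/6)$ is a small constant fixed below.

For $i=1,2,3$, let $\Sigma_k(i)$ be the union of
\[
\text{the strip }\ \R/\Z\times[-i\eta_k,i\eta_k]\quad\text{and the annuli }\ iI_u\times\R/M_u\Z,\quad u\in V_k,
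\]
where the annulus of $u$ is glued to the strip along $iI_u\times[-i\eta_k,i\eta_k]$. The coordinates are $(r,\theta)$, and the area form is $dr\wedge d\theta$. These compact surfaces are nested, and
\[
H_1(\Sigma_k(i))=\Z e\oplus\Lambda_k,\qquad H_2(\Sigma_k(i))=0.
\]
Here $e$ is the core of the strip and $v_u$ is the core of the annulus of $u$.

Reducing $\theta$ modulo $M_u$ on the annuli of the children of $u$ defines an area-preserving immersion
\[
\pr_k:\Sigma_{k+1}(3)\to\operatorname{int}\Sigma_k(1).
\]
It fixes $e$ and acts as $\mu_k$ on $\Lambda_{k+1}$.

\smallskip
\noindent{\bf The twists.}
For each bead $u$ choose a smooth function $h_u:[0,1]\to\R$ with $\int_0^1h_u=M_u$. We require that $h_u=0$ to the left, and $h_u=M_u$ to the right, of some compact subinterval of $\operatorname{int}I_u$. Let $\tau_u$ be the map
\[
(r,\theta)\mapsto(r,\theta+h_u(r))
\]
on the annulus of $u$, extended by the identity. It is area-preserving and is supported in $\operatorname{int}\Sigma_k(1)$.

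The $\tau_u$ with $u\in V_k$ have disjoint supports. So $v_u\mapsto\tau_u$ defines an action of $\Lambda_k$ on $\Sigma_k(i)$, and we use the same letter for an element of $\Lambda_k$ and for the corresponding map. In homology, $\lambda\in\Lambda_k$ sends $e$ to $e+\lambda$ and fixes $\Lambda_k$ pointwise.

\smallskip
\noindent{\bf Separating the sheets.}
We use the extra factor $\C^{n-2}$ to turn immersions into embeddings. This is where $n\ge3$ is needed. Let $D(R)\subset\C^{n-2}$ be the closed ball of radius $R$. For an open set $O$, let $\Ham(O)$ be the group of time-one maps of Hamiltonians with compact support in $O$.

Let $\pr:\Sigma'\to\Sigma$ be an area-preserving immersion of open surfaces. Call a smooth function $\chi:\Sigma'\to\C$ \emph{separating} if $(\pr,\chi)$ is injective. Let $\Theta_\chi^\delta$ be the time-$\delta$ map of the Hamiltonian $(x,w)\mapsto\langle-i\chi(x),w_1\rangle$ on $\Sigma'\times\C^{n-2}$, and put
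\[
\iota_\chi=(\pr\times\mathrm{id})\circ\Theta^\delta_\chi .
\]

\begin{lemma}\label{l.emb}
Let $C\subset\Sigma'$ be a compact subsurface, let $(\chi_t)_{t\in[0,1]}$ be a smooth path of separating functions, and let $O$ be an open neighborhood of $\pr(C)\times\{0\}$. For all small $\delta>0$, each $\iota_{\chi_t}$ is a symplectic embedding of $W=C\times D(\delta^2)$ into $O$, homotopic in $O$ to $(x,w)\mapsto(\pr x,0)$. Moreover, $\iota_{\chi_1}=\varphi\circ\iota_{\chi_0}$ on $W$ for some $\varphi\in\Ham(O)$.
\end{lemma}

\begin{proof}
Along the flow, $\dot w=(\chi_t(x),0,\dots,0)$ and $\dot x=O(|w|)$. So the flow is defined on $W$ up to time $\delta$, and it moves $x$ by $O(\delta^2)$. Each point $(x,w)$ of $\Theta^\delta_{\chi_t}(W)$ satisfies $w_1=\delta\chi_t(x)+O(\delta^2)$, and $x$ lies in a fixed compact neighborhood $C'$ of $C$. The statements about the image and the homotopy follow.

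Since $\pr$ is a local diffeomorphism, the pairs $x\ne x'$ in $C'$ with $\pr x=\pr x'$ form a compact set. On that set $|\chi_t(x)-\chi_t(x')|$ is bounded below, uniformly in $t$. Hence, for small $\delta$, the map $\pr\times\mathrm{id}$ is injective on $\Theta^\delta_{\chi_t}(W)$. So $\iota_{\chi_t}$ is a symplectic embedding of a neighborhood of $W$.

Let $\varpi$ be a primitive of the symplectic form on $\Sigma\times\C^{n-2}$. Since $\Theta^\delta_{\chi_t}$ comes from a Hamiltonian flow, $\iota_{\chi_t}^*\varpi-(\pr\times\mathrm{id})^*\varpi$ is exact, with a primitive that is smooth in $t$. By Cartan's formula, the velocity of the isotopy $\iota_{\chi_t}$ is a Hamiltonian vector field near $\iota_{\chi_t}(W)$. Cutting off its Hamiltonian inside $O$ gives $\varphi$.
\end{proof}

\noindent{\bf The necklaces.}
We now choose radii $R_k>0$ and put
\[
W_k=\Sigma_k(2)\times D(2R_k),\qquad P_k=\operatorname{int}\bigl(\Sigma_k(1)\times D(R_k)\bigr).
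\]
The group $\Lambda_k$ acts on the first factor, preserving $W_k$ and $P_k$.

To begin, embed the annulus of $\Sigma_0(3)$ in $\C$ by $(r,\theta)\mapsto\sqrt{(1+r)/\pi}\,e^{2\pi i\theta}$. Extend the segment $\theta=0$ to a smooth embedded circle that crosses this annulus exactly once more. For small $\eta_0$, a tubular neighborhood of this circle gives an area-preserving embedding of the strip that agrees with the embedding of the annulus where the two are glued. (Extend the coordinates $(r,\theta)$ in any way, and then reparametrize $\theta$ for each $r$ to correct the area form.)

We obtain an immersion $\Sigma_0(3)\to\C$. A function equal to $0$ on the annulus, and to $1$ on the part of the strip over the second crossing, is separating. Lemma \ref{l.emb} gives $R_0$ and a symplectic embedding $W_0\to\C^{n-1}$.

Give $\CP$ the symplectic form obtained by reduction of $\{s=1\}$. After a homothety of $\C^{n-1}$, we may place the image of $W_0$ in a Darboux ball of $\CP$. Call the resulting embedding $J_0$. It is symplectic up to a constant factor, so it transports Hamiltonian isotopies to Hamiltonian isotopies.

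\begin{prop}\label{p.trade}
Given $R_k$, there are $R_{k+1}>0$ and a symplectic embedding $\iota_k:W_{k+1}\to P_k$, homotopic to $(x,w)\mapsto(\pr_kx,0)$, with the following property. For every $\lambda\in\Lambda_{k+1}$ there is $\varphi\in\Ham(P_k)$ such that
\begin{equation}\label{e.trade}
\iota_k\circ\lambda=\varphi\circ(\mu_k\lambda)\circ\iota_k .
\end{equation}
\end{prop}

\begin{proof}
Two points of $\Sigma_{k+1}(3)$ with the same image under $\pr_k$ have the same coordinate $r$. If they are distinct, they lie in the same annulus. So a function is separating as soon as it is injective on each circle $r=\mathrm{const}$ of each annulus.

Choose a smooth $\chi$ equal to $e^{2\pi i\theta/M_c}$ on the annulus of $c$, for every $c\in V_{k+1}$. For each such $c$, choose a smooth path $\chi_t$ from $\chi$ to $\chi\circ\tau_c$ with
\[
\chi_t=e^{2\pi i(\theta+th_c(r))/M_c}\ \text{ on the annulus of }c,\qquad \chi_t=\chi\ \text{ on the other annuli}.
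\]
Such a path exists because there is no constraint on the rest of the strip, and the smooth extensions form an affine space. All these functions are separating.

Apply Lemma \ref{l.emb} to these finitely many paths, with a common $\delta$, with $C=\Sigma_{k+1}(2)$, and with $O=\operatorname{int}(\Sigma_k(1)\times D(R_k/2))$. Put $2R_{k+1}=\delta^2$ and $\iota_k=\iota_\chi$.

The action of $\Lambda_k$ normalizes $\Ham(P_k)$. Hence the $\lambda$ for which \eqref{e.trade} can be solved form a subgroup, and it suffices to treat $\lambda=\tau_c$. Let $u$ be the parent of $c$. Let $\bar\tau_c$ be the map $(r,\theta)\mapsto(r,\theta+h_c(r))$ on the annulus of $u$, extended by the identity. Since $M_u$ divides $M_c$, this is well defined, and $\pr_k\circ\tau_c=\bar\tau_c\circ\pr_k$. Also $\Theta^\delta_\chi\circ\tau_c=\tau_c\circ\Theta^\delta_{\chi\circ\tau_c}$. Therefore
\[
\iota_k\circ\tau_c=\bar\tau_c\circ\iota_{\chi\circ\tau_c}=\bar\tau_c\circ\varphi_1\circ\iota_k
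\]
for some $\varphi_1\in\Ham(O)$.

The function $h_c-m_ch_u$ has compact support in $\operatorname{int}I_u$, and its integral is $M_c-m_cM_u=0$. So it has a primitive $G(r)$ with compact support in $\operatorname{int}I_u$. Regard $G$ as a function on the annulus of $u$, extended by zero. The time-one map of $G$ is $\bar\tau_c\tau_u^{-m_c}$. Multiply $G$ by a function of $|w|$ that equals $1$ on $D(R_k/2)$ and has support in the interior of $D(R_k)$. This gives $\varphi_2\in\Ham(P_k)$ with $\bar\tau_c=\varphi_2\tau_u^{m_c}$ on $O$. Now \eqref{e.trade} holds with $\varphi=\varphi_2\,\tau_u^{m_c}\varphi_1\tau_u^{-m_c}$.
\end{proof}

\noindent{\bf The functions.}
Define embeddings $J_k^\alpha:W_k\to\CP$ by
\[
J_0^\alpha=J_0,\qquad J_{k+1}^\alpha=J_k^\alpha\circ b_k^\alpha\circ\iota_k,
\]
and put $N_k^\alpha=J_k^\alpha(W_k)$. Then $N_{k+1}^\alpha\subset J_k^\alpha(P_k)\subset\operatorname{int}N_k^\alpha$.

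Choose a smooth $\zeta_k:W_k\to[0,1]$ that vanishes on $P_k$ and equals $1$ near $\partial W_k$. We take it of the form $1-A(x)B(|w|)$ with $A=1$ on $\Sigma_k(1)$, so that it is $\Lambda_k$-invariant. Let $\zeta_k^\alpha$ equal $\zeta_k\circ(J_k^\alpha)^{-1}$ on $N_k^\alpha$ and $1$ elsewhere. This is a smooth function on $\CP$, and for fixed $T$ and $k$ there are only finitely many such functions as $\alpha$ varies.

Given $\varepsilon>0$ and $N\ge2$, choose $\varepsilon_k>0$, independent of $\alpha$, with $\varepsilon_k\|\zeta_k^\alpha\|_{C^{N+k}}\le2^{-k-1}\varepsilon$ for all $\alpha$. Put
\[
\mathbf R(T,\alpha)=F^\alpha=\sum_{k\ge0}\varepsilon_k\zeta_k^\alpha .
\]
This function is smooth and nonnegative, and its $C^N$-norm is at most $\varepsilon$. Its zero set is $\bigcap_kN_k^\alpha\neq\emptyset$. We take $\varepsilon$ so small that $F^\alpha\in\mathcal U$ and $X_{F^\alpha}\in\mathcal C_n$.

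All choices needed for the $k$-th term involve only the beads of levels at most $k$, and we make them as functions of this finite information. The $k$-th term is then locally constant in $(T,\alpha)$. Hence $\mathbf R$ is continuous.

\subsection{The easy part: telling the domains apart}
We prove items (3) and (4) of Theorem \ref{t.main}.

The sets $N_k^\alpha$ and the sets $\{F^\alpha<\delta\}$ are two neighborhood bases of the zero set of $F^\alpha$. The Hopf bundle is trivial over the Darboux ball, and $H_2(N_k^\alpha\times S^1)=H_1(N_k^\alpha)$. So the tower $H_2(Y_{F^\alpha}(\delta))$ is pro-isomorphic to the tower $H_1(N_k^\alpha)$. Through the maps $J_k^\alpha$, the latter is the tower
\begin{equation}\label{e.tower}
\Z e\oplus\Lambda_{k+1}\to\Z e\oplus\Lambda_k,\qquad(\ell,\lambda)\mapsto(\ell,\ \mu_k\lambda+\ell b_k^\alpha).
\end{equation}
By Theorem \ref{t.inv}, the pro-isomorphism type of \eqref{e.tower} is a symplectic invariant of $X_{T,\alpha}$.

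If $T$ is well-founded, Lemma \ref{l.arith}(3) shows that the inverse limit of \eqref{e.tower} is $\Z^2$ for $\alpha=0$ and $\Z$ for $\alpha\notin\Q$. This proves (3).

Now let $T=\{\emptyset\}$. At level $j+1$ the tower has coordinates $(\ell,y,x_j)$, and its maps are given by $x_j=2x_{j+1}+\alpha_j\ell$. The direct limit of the dual groups is therefore the group $A_\alpha$ of linear forms on $\Q^3$ generated by
\[
\ell,\qquad y,\qquad 2^{-j}\Bigl(x_0-\ell\sum_{i<j}\alpha_i2^i\Bigr)\quad(j\ge0).
\]
The vectors in $\Q_2^3$ on which all these forms take values in $\Z_2$ span the plane $\{x_0=\alpha\ell\}$. An isomorphism $A_\alpha\to A_\beta$ is induced by a matrix in $GL_3(\Q)$, which must carry one of the two corresponding planes to the other. So $\alpha$ and the matrix determine $\beta$. There are only countably many matrices, and (4) follows.

\subsection{Construction of the symplectomorphism}
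It remains to prove items (1) and (2). We first work in $\CP$.

\begin{prop}\label{p.conj}
Let $(\lambda_k)$ be a solution of \eqref{e.sys}, or of a finite initial part of it. There are $\varphi_k\in\Ham(J_k^\beta(P_k))$ such that, whenever $\lambda_k$ is defined, the map $\psi_k=\varphi_{k-1}\circ\dots\circ\varphi_0$ satisfies
\[
\psi_k\circ J_k^\alpha=J_k^\beta\circ\lambda_k,\qquad \zeta_j^\beta\circ\psi_k=\zeta_j^\alpha\quad(j\le k).
\]
\end{prop}

\begin{proof}
For $k=0$ we have $\psi_0=\mathrm{id}$ and $\lambda_0=0$, so there is nothing to prove. Suppose that the claim holds for $k$. Take $\varphi$ from Proposition \ref{p.trade} for $\lambda=\lambda_{k+1}$. Let $\varphi_k$ be its conjugate by $J_k^\beta b_k^\beta$, extended by the identity. Then \eqref{e.trade} and \eqref{e.sys} give
\begin{align*}
J_{k+1}^\beta\lambda_{k+1}&=J_k^\beta\, b_k^\beta\,\varphi\,(\mu_k\lambda_{k+1})\,\iota_k
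=\varphi_k\,J_k^\beta\,(b_k^\beta+\mu_k\lambda_{k+1})\,\iota_k\\
&=\varphi_k\,J_k^\beta\,\lambda_k\,b_k^\alpha\,\iota_k=\psi_{k+1}J_{k+1}^\alpha .
\end{align*}
Since $\zeta_{k+1}$ is $\Lambda_{k+1}$-invariant, it follows that $\zeta^\beta_{k+1}\circ\psi_{k+1}=\zeta_{k+1}^\alpha$. For $j\le k$, the function $\zeta_j^\beta$ vanishes on $J_k^\beta(P_k)$, so it is preserved by $\varphi_k$.
\end{proof}

Next we lift these maps to $\C^n$. Put $s_k=1-2^{-k-1}$. Let $H_t$ be a Hamiltonian that generates $\varphi_k$ and is supported in $N_k^\beta$. Let $\xi$ be smooth, with $\xi(c)=0$ for $c\le s_k$ and $\xi(c)=c$ for $c\ge s_{k+1}$. Let $\hat\varphi_k$ be the time-one map of $\xi(s(z))H_t([z])$ on $\C^n$.

This Hamiltonian is invariant under $z\mapsto e^{i\theta}z$, so its flow preserves $s$. The reduced form on $\{s=c\}/S^1$ is $c$ times the form on $\CP$. Hence:
\begin{itemize}
\item $\hat\varphi_k$ covers $\varphi_k$ on $\{s\ge s_{k+1}\}$;
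\item $\hat\varphi_k$ is the identity on $\{s\le s_k\}$, and also where $[z]\notin N_k^\beta$.
\end{itemize}
So $\Psi_k=\hat\varphi_{k-1}\circ\dots\circ\hat\varphi_0$ is a symplectomorphism of $\C^n$ that preserves $s$ and covers $\psi_k$ on $\{s\ge s_k\}$.

\begin{proof}[Proof of Theorem \ref{t.main}(1)]
By Lemma \ref{l.arith}(1), the map $\Psi_k$ can be constructed for every $k$. Our domains all contain $\{s<1\}$, so
\[
\Psi_k(X_{F^\alpha})=X_{F^\alpha\circ\psi_k^{-1}}.
\]
By Proposition \ref{p.conj}, $|F^\alpha\circ\psi_k^{-1}-F^\beta|\le\sum_{j>k}\varepsilon_j$. This tends to $0$, so the distance is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}(2)]
By Lemma \ref{l.arith}(2), the whole system \eqref{e.sys} has a solution. So we have one infinite sequence $(\hat\varphi_k)$. Consider the open sets
\[
O_k^\alpha=\{s<s_k\}\cup\{s>s_k,\ [z]\notin N_k^\alpha\}.
\]
Since $\psi_k(N_k^\alpha)=N_k^\beta$, we have $\Psi_k(O_k^\alpha)=O_k^\beta$. Every $\hat\varphi_j$ with $j\ge k$ is the identity on $O_k^\beta$. Therefore
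\begin{equation}\label{e.stable}
\Psi_j=\Psi_k\ \text{ on }O_k^\alpha\qquad(j\ge k).
\end{equation}

Each $z\in X_{F^\alpha}$ lies in $O_k^\alpha$ for all large $k$. Indeed, either $s(z)<1$, or else $F^\alpha([z])>0$ and so $[z]\notin\bigcap_kN_k^\alpha$. The same holds with $\beta$ in place of $\alpha$.

For $z\in O_k^\alpha$, we claim that $z\in X_{F^\alpha}$ if and only if $\Psi_k(z)\in X_{F^\beta}$. If $s(z)<s_k$, both statements are true. Otherwise $\zeta_j^\alpha([z])=1=\zeta_j^\beta(\psi_k[z])$ for all $j>k$. Together with Proposition \ref{p.conj}, this gives $F^\beta(\psi_k[z])=F^\alpha([z])$, and the claim follows.

By \eqref{e.stable}, the sequence $\Psi_k$ is eventually constant near each point of $X_{F^\alpha}$. Its limit $\Psi$ is thus a local symplectomorphism from $X_{F^\alpha}$ to $X_{F^\beta}$. It is injective, because any two points lie in a common $O_k^\alpha$. It is surjective, because each point of $X_{F^\beta}$ lies in some $O_k^\beta=\Psi_k(O_k^\alpha)$. Hence $X_{T,\alpha}\cong X_{T,\beta}$.
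\end{proof}

This completes the proof of Theorem \ref{t.main}, and with it the proofs of Theorems \ref{t.nonborel} and \ref{t.num}.

\section{Open questions}\label{s.q}

\begin{enumerate}
\item Are two domains in $\mathcal C_2$ at distance zero symplectomorphic? Is $\cong$ Borel on $\mathcal C_2$? Our necklaces do not fit in $\mathbb{CP}^1$.
\item Is isomorphism of countable graphs Borel reducible to $\cong$ on $\mathcal C_n$? Theorem \ref{t.nonborel} concerns $\cong$ as a set of pairs and does not decide this.
\item Does distance zero imply symplectomorphism for domains with real-analytic boundary, or for domains whose closed characteristics are all nondegenerate?
\end{enumerate}

\appendix
\section{Where the notation is defined}
\begin{description}
\item[Section 1] $\mathcal C_n$, $\cong$, $d$, $\Trees$, $s$, $X_F$, $X_{T,\alpha}$.
\item[Section 2] $Y_F(\delta)$, $\mathcal A_K$, $f_K$, $\kappa$, $\h$, $\rho$, $\sigma$, $\Delta_k$, $G_j$, $K_j$.
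\item[Section 3.1] $T^*$, $p_a$, $m_c$, $V_k$, $\Lambda_k$, $\mu_k$, $b_k^\alpha$.
\item[Section 3.2] $M_u$, $\Sigma_k(i)$, $\pr_k$, $\tau_u$, $W_k$, $P_k$, $\iota_k$, $J_k^\alpha$, $N_k^\alpha$, $\zeta_k^\alpha$, $F^\alpha$.
\end{description}

\end{document}
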